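\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\providecommand{\SL}{\operatorname{SL}}
\providecommand{\GL}{\operatorname{GL}}
\providecommand{\PGL}{\operatorname{PGL}}
\providecommand{\sym}{\operatorname{sym}}
\newcommand{\E}{\mathbb E}
\newcommand{\PT}{\mathbb P_T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}

\begin{document}

\title[Non-vanishing of periods of Maass forms]{Non-vanishing of Maass forms at CM points and along closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\{u_j\}$ be an orthonormal basis of Hecke-Maass cusp forms for $\SL(2,\mathbb Z)$, ordered by eigenvalue. We prove that at any given CM point, and along any given closed geodesic, a positive proportion of the $u_j$ have a non-zero period. The proportion is bounded below by an absolute constant. We also obtain simultaneous non-vanishing at all CM points of a suitable discriminant, and an unconditional lower bound towards the Keating-Snaith law for the associated Rankin-Selberg central values.
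\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic question about a period of automorphic forms is how often it vanishes. We consider the compact toric periods on the modular surface, keeping the cycle fixed and letting the eigenvalue grow. Let $\{u_j\}$ be an orthonormal basis of Hecke-Maass cusp forms for $\SL(2,\mathbb Z)$, with eigenvalues $1/4+t_j^2$. We put $P_{\mathcal C}(u)=u(z)$ if $\mathcal C$ is a CM point $z$, and $P_{\mathcal C}(u)=\int_{\mathcal C}u\,ds$ if $\mathcal C$ is a closed geodesic. Our main result determines the order of magnitude of the number of non-zero periods.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. If $\mathcal C$ is a CM point or a closed geodesic and $T\geq T_0(\mathcal C)$, then
\begin{equation*}
\frac{\#\{j: t_j\leq T,\ u_j \text{ even},\ P_{\mathcal C}(u_j)\neq 0\}}{\#\{j: t_j\leq T\}}\geq c.
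\end{equation*}
\end{thm}

For the existence of infinitely many non-zero periods on hyperbolic surfaces we refer to Zelditch \cite{Zel} and Reznikov \cite{Rez}. Unusually large periods on arithmetic surfaces were found by Mili\'cevi\'c \cite{Mil} and Michels \cite{Mic}. The opposite problem, where the form is fixed and the cycle varies, was studied by Michel-Venkatesh \cite{MV1} and Constantinescu-Nordentoft \cite{CN}. For the vertical geodesic from $0$ to $i\infty$ the period is a multiple of $L(1/2,u_j)$, and positive proportion non-vanishing was proved by Liu \cite{Liu}. For $L$-functions of degree four, positive proportions have been obtained by mollification in the level aspect \cite{KMV}, in the weight aspect \cite{WW} and at the special point $1/2+it_j$ \cite{Luo, Qi}.

A routine use of Waldspurger's formula and the spectral large sieve produces $T^{2-\epsilon}$ non-zero periods. To our knowledge, Theorem \ref{thm:main} is the first positive proportion result for a fixed CM point or closed geodesic. Such a statement is not formal. On certain arithmetic hyperbolic $3$-manifolds, the analogous sums over special points vanish for all eigenforms outside a subsequence of density zero \cite{RuS}.

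For many discriminants, including all those with odd class number, we can treat all CM points at once and find the size of the values.

\begin{thm}\label{thm:main2}
Let $D<0$ be a fundamental discriminant whose class group has no element of order $4$. Put $\nu=2$ if every class has order at most $2$, and $\nu=1$ otherwise. For $\epsilon>0$ and $T\geq T_0(D,\epsilon)$, at least $cT^2$ even forms with $t_j\leq T$ satisfy
\begin{equation*}
(\log T)^{-\nu/4-\epsilon}\leq |u_j(z)|\leq (\log T)^{-\nu/4+\epsilon}
\end{equation*}
at every CM point $z$ of discriminant $D$. Here $c>0$ is absolute.
\end{thm}

By a ring class character of a real or imaginary quadratic field we mean a Hecke character $\chi$ of finite order that is trivial on the ideles of $\mathbb Q$. Let $\theta_\chi$ be its theta series. Put $\nu_\chi=2$ if $\chi^2=1$, and $\nu_\chi=1$ otherwise. The next result is a lower bound towards the log-normal law predicted by Keating and Snaith \cite{KeS}.

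\begin{thm}\label{thm:main3}
Let $\chi$ be a ring class character and let $a<b$. For all large $T$ there are $\gg_{a,b}T^2$ even forms with $t_j\leq T$ such that $L(1/2,u_j\times\theta_\chi)>0$ and
\begin{equation*}
a<\frac{\log L(1/2,u_j\times\theta_\chi)+\frac{\nu_\chi}{2}\log\log T}{\sqrt{\nu_\chi\log\log T}}<b.
\end{equation*}
\end{thm}

By Waldspurger's formula, $P_{\mathcal C}(u_j)$ is a sum of square roots of central values with unknown phases. Knowing that these values are non-zero therefore does not suffice. We show instead that, for a positive proportion of forms, one term is much larger than all the others. This idea is borrowed from the work of Bombieri and Hejhal \cite{BH} on linear combinations of Euler products. The smaller terms are bounded from above by the method of Radziwi\l\l\ and Soundararajan \cite{RS1}. The largest one is bounded from below by mollified moments, weighted by polynomials in sums over small primes as in \cite{BELP, RS2}. The mollifier imitates an Euler product (cf.\ \cite{LR}), and we use cutoffs that are smooth on a logarithmic scale (cf.\ \cite[Appendix D]{GT}). The main analytic input is a twisted second moment (Theorem \ref{thm:second}). It contains an off-diagonal main term, which we identify from the functional equation without computing it. This is what makes $c$ independent of $\mathcal C$. The resulting constant is very small and we do not evaluate it.

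\section{Notation and preliminary results}

We write $C$ for large and $\delta$ for small positive absolute constants, not necessarily the same at each occurrence. Implied constants may depend on $\epsilon$, on orders of derivatives and on the fixed characters. A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$. As usual, $e(x)=\exp(2\pi ix)$.

Let $\lambda_j(n)$ be the Hecke eigenvalues and $\epsilon_j=\pm1$ the parity of $u_j$. We set $\lambda_j(-n)=\epsilon_j\lambda_j(n)$ and $\alpha_j=2/L(1,\sym^2u_j)$. Recall that $\lambda_j(n)\ll n^{7/64+\epsilon}$ by \cite{KS}, and that $\#\{j:t_j\leq T\}\sim T^2/12$. The Eisenstein series have Hecke eigenvalues $\tau_t(n)=\sum_{ab=n}(a/b)^{it}$.

Let $\rho_\chi$ be the Galois representation induced from a ring class character $\chi$ of a quadratic field $K$. If $\chi^2\neq1$, it is irreducible with dihedral image. If $\chi^2=1$, it equals $\psi_1\oplus\psi_2$ for two distinct real primitive Dirichlet characters (we allow the trivial character). The letter $\rho$ stands for one of $\rho_\chi$, $\psi$ or $\psi\oplus\psi$, where $\psi$ is real and primitive. Let $r\in\{1,2\}$ be its dimension and $q$ its conductor, and write
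\begin{equation*}
L(s,\rho)=\sum_{n\geq1}\frac{a(n)}{n^s}=\prod_p\prod_{i\leq r}\big(1-\beta_i(p)p^{-s}\big)^{-1},\qquad b(p)=\sum_{i\leq r}\beta_i(p)^2.
\end{equation*}
The $a(n)$ are real and $|\beta_i(p)|\leq1$. When $\rho=\rho_\chi$ we often use $\chi$ as a subscript. The inner product of the characters of $\rho_\chi$ and $\rho_{\chi'}$ (for the same $K$) is $\nu_\chi$ if $\chi'=\chi^{\pm1}$ and zero otherwise. Moreover, every irreducible constituent of $\rho_\chi$ is orthogonal. Chebotarev's theorem therefore gives
\begin{equation}\label{eq:cheb}
\begin{split}
\sum_{p\leq x}\frac{a_\chi(p)a_{\chi'}(p)}{p}&=\mathbf 1_{\chi'=\chi^{\pm1}}\,\nu_\chi\log\log x+O(1),\\
\sum_{p\leq x}\frac{b_\chi(p)}{p}&=\nu_\chi\log\log x+O(1).
\end{split}
\end{equation}

If $r=2$, then $\omega(p)=\beta_1(p)\beta_2(p)$ defines a Dirichlet character modulo $q$, which is non-principal for $\rho=\rho_\chi$. If $r=1$, we read $L(s,\omega)$ as $1$. The twist of $u_j$ by $\rho$ has the entire $L$-function
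\begin{equation*}
L_j(s,\rho)=L(2s,\omega)\sum_{n\geq1}\frac{a(n)\lambda_j(n)}{n^s}.
\end{equation*}
Thus $L_j(s,\rho_\chi)=L(s,u_j\times\theta_\chi)$, and direct sums correspond to products. The conductor is $q^2$, and the gamma factor is $\prod_{i\leq r}\prod_\pm\Gamma_{\mathbb R}(s+\kappa_i\pm it_j)$ with $\kappa_i\in\{0,1\}$. Since $u_j$ has level one and $\rho$ is self-dual, the root number is $\epsilon_j^r$. We abbreviate $L_j(\rho)=L_j(1/2,\rho)$. By \cite{Guo, JC}, we have $L_j(\rho)\geq0$.

\begin{lem}(Waldspurger's formula)\label{lem:wald}
Let $\mathcal C$ be a CM point or a closed geodesic, attached to the field $K$. There are a non-empty finite set $\Xi$ of ring class characters of $K$, no two of which are inverse to each other, and a finite set $\Sigma$ of primes, such that for all even $u_j$
\begin{equation*}
P_{\mathcal C}(u_j)=\sum_{\chi\in\Xi}P_\chi(j),\qquad |P_\chi(j)|^2=J(t_j)\,\alpha_jL_j(\rho_\chi)\prod_{p\in\Sigma}I_{\chi,p}(\lambda_j(p)).
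\end{equation*}
Here $J>0$ does not depend on $\chi$, and each $I_{\chi,p}$ is analytic and not identically zero on the interval $|\lambda|<p^{1/2}+p^{-1/2}$.
\end{lem}

\begin{proof}
The cycle comes from an embedding $K\to M_2(\mathbb Q)$, which defines a torus $\bT\subset\PGL(2)$. Choose $g\in\SL(2,\mathbb R)$ such that $g^{-1}\bT(\mathbb R)g$ is the rotation group or the diagonal group. Let $\varphi_j$ be the adelic lift of $u_j$. It is right invariant under $\mathbf K=\mathrm{O}(2)\times\GL(2,\widehat{\mathbb Z})$, because $u_j$ is even. Let $U$ be the product of the identity component of $\bT(\mathbb R)$ and $\bT(\mathbb A_f)\cap\PGL(2,\widehat{\mathbb Z})$. For a character $\chi$ of the finite group $\bT(\mathbb Q)\backslash\bT(\mathbb A)/U$, put
\begin{equation*}
\Pi_\chi(j)=\int_{\bT(\mathbb Q)\backslash\bT(\mathbb A)}\varphi_j(tg)\chi(t)\,dt.
\end{equation*}
By orthogonality, $\sum_\chi\Pi_\chi(j)$ is a fixed positive multiple of $P_{\mathcal C}(u_j)$.

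Identify $\mathbb Q^2$ with $K$, and let $\iota\in\GL(2,\mathbb Q)$ be the Galois conjugation. It acts on $\bT$ by inversion. The lattice $\mathbb Z^2$ is a locally principal ideal of an order in $K$, and the normalizer of $\bT(\mathbb R)$ lies in $\bT(\mathbb R)g\mathrm O(2)g^{-1}$. Hence $\iota g\in t_1g\mathbf K$ for some $t_1\in\bT(\mathbb A)$, and so $\Pi_{\bar\chi}(j)=\bar\chi(t_1)\Pi_\chi(j)$. Grouping $\chi$ with $\bar\chi$, we get $P_{\mathcal C}(u_j)=\sum c_\chi\Pi_\chi(j)$. Here $\chi$ runs over representatives modulo inversion, the $c_\chi$ do not depend on $j$, and $c_1\neq0$.

Let $\Sigma$ be a large enough non-empty finite set of primes. By \cite[Proposition 7]{Wal}, $|\Pi_\chi(j)|^2$ is a fixed positive multiple of
\begin{equation*}
\frac{L^\Sigma_j(1/2,\rho_\chi)}{L^\Sigma(1,\sym^2u_j)}\prod_{v\in\Sigma\cup\{\infty\}}\int_{\bT(\mathbb Q_v)}\Psi_{j,v}(g_v^{-1}tg_v)\chi_v(t)\,dt,
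\end{equation*}
where $\Psi_{j,v}$ is the spherical function of $u_j$ at $v$, $g_\infty=g$ and $g_p=1$. For imaginary $K$ the archimedean integral is constant, and we take $J=1$. For real $K$ it is a fixed multiple of $(1+\chi_\infty(-1))J(t_j)$, where
\begin{equation*}
J(t)=\int_{-\infty}^\infty P_{-1/2+it}(\cosh x)\,dx=\left|\frac{\Gamma(1/4+it/2)}{\Gamma(3/4+it/2)}\right|^2.
\end{equation*}
At a prime $p$, the values of $\Psi_{j,p}$ are polynomials in $\lambda_j(p)=p^s+p^{-s}$, and the integral converges locally uniformly for $|\Re s|<1/2$. It is thus analytic in $\lambda_j(p)$. The omitted Euler factors are analytic and non-zero in the same range. We absorb them and all constants into $I_{\chi,p}$, and discard the $\chi$ whose contribution vanishes identically. The trivial character remains, since the spherical function with $\lambda=2$ is positive.
\end{proof}

For the CM points $z_{\mathfrak a}$ of a fundamental discriminant $D<0$, and a class group character $\chi$, the formula is explicit (see \cite{Zh, MV1}):
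\begin{equation}\label{eq:zhang}
\Big|\sum_{\mathfrak a}\chi(\mathfrak a)u_j(z_{\mathfrak a})\Big|^2=c_D\,\alpha_jL_j(\rho_\chi),\qquad c_D>0.
\end{equation}

For the rest of this section let $\rho=\rho_\chi$ with $\chi^2\neq1$. Then $\theta_\chi$ is a cuspidal newform of level $q$ and character $\omega$. It is holomorphic of weight one, or a Maass form of weight zero and eigenvalue $1/4$. For $\gamma\in\SL(2,\mathbb Z)$, let $a_\gamma(n)$, $n\in q^{-1}\mathbb Z$, be the Fourier coefficients of $\theta_\chi|\gamma$. Only finitely many forms $\theta_\chi|\gamma$ occur.

\begin{lem}(The Voronoi formula)\label{lem:vor}
Let $\gamma=\left(\begin{smallmatrix}\bar v&*\\c&v\end{smallmatrix}\right)\in\SL(2,\mathbb Z)$ with $c\geq1$, and let $F\in C_c^\infty(0,\infty)$. Then
\begin{equation*}
\sum_na(n)e\Big(\frac{n\bar v}{c}\Big)F(n)=\frac1c\sum_{0\neq n\in q^{-1}\mathbb Z}a_\gamma(n)e\Big(-\frac{nv}{c}\Big)\int_0^\infty F(y)\mathcal J\Big(\frac{ny}{c^2}\Big)dy.
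\end{equation*}
Up to constant factors, $\mathcal J(x)$ is $J_0(4\pi\sqrt x)$ or $Y_0(4\pi\sqrt x)$ for $x>0$, and it is $0$ or $K_0(4\pi\sqrt{|x|})$ for $x<0$.
\end{lem}

\begin{proof}
This is the usual formula, with the dual sum left at the cusp $\gamma\infty$. See, for instance, \cite[Section 6]{AC}.
\end{proof}

\begin{lem}\label{lem:shift}
Let $1\leq d,k\leq P$ be integers, and let $h\in q^{-1}\mathbb Z$ with $|h|\leq P$. Let $F$ be supported in $[N,2N]$, where $N\geq 2P$, and satisfy $F^{(i)}\ll(P/N)^i$. Then
\begin{equation*}
\sum_ma(dm)a_\gamma(km+h)F(m)=\mathbf 1_{h=0}\,c_\gamma(d,k)\int F(x)\,dx+O(P^CN^{11/12}),
\end{equation*}
where $c_\gamma(d,k)$ depends neither on $F$ nor on $N$.
\end{lem}

\begin{proof}
The form $(\theta_\chi|\gamma)(qz)$ is a cusp form for $\Gamma_1(q^2)$. For $n>0$, $a_\gamma(n)$ is therefore a fixed linear combination of terms $a'(qn/f)$, where $f\mid q^2$ and $a'$ gives the coefficients of a newform $\theta'$ (and vanishes off the integers). We treat one such term.

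Let $h\neq0$. The Hecke relation
\begin{equation*}
a(dm)=\sum_{l\mid(d,m)}\mu(l)\omega(l)a(d/l)a(m/l)
\end{equation*}
reduces us to smooth sums of $a(m)a'(n)$ over $fn-qklm=qh$. We divide this equation by $(f,qkl)$ and apply Harcos' estimate \cite[Theorem 1]{Har}. It states that, for fixed cusp forms of any level and character and for coprime $l_1,l_2$, such a sum over $l_1m-l_2n=h'\neq0$ is $O(P^{11/10}Y^{9/10+\epsilon})$, when $l_1m,l_2n\asymp Y$ and the weight varies on the scale $Y/P$. Here $Y\ll P^CN$, so this is admissible.

Let $h=0$. The series $\sum_ma(dm)a'(qkm/f)m^{-s}$ equals $L(s,\theta_\chi\times\theta')$ times an Euler product that is holomorphic and $O(P^C)$ in $\Re s\geq3/4$. Its only possible singularity there is a simple pole at $s=1$. Mellin inversion and a shift to $\Re s=3/4$ give the claim.
\end{proof}

\section{Choice of weight functions}

We put $Z=T^\eta$, where $\eta>0$ is a small absolute constant to be fixed in Section \ref{sec:moll}. In error terms of the form $T^{-\delta}Z^C$, the constants $C$ and $\delta$ will not depend on $\eta$. Fix a smooth function $w_0\not\equiv0$ supported in $[1/2,1]$ with $0\leq w_0\leq1$, and define
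\begin{equation*}
N_T=\frac{2}{\pi^2}\int_0^\infty t\,w_0(t/T)\,dt\asymp T^2,\qquad d\mu_T(t)=\frac{2t\,w_0(t/T)}{\pi^2N_T}\,dt,
\end{equation*}
\begin{equation*}
\langle F_j\rangle=\frac1{N_T}\sum_j\alpha_jw_0(t_j/T)F_j,\qquad \langle F_j\rangle_+=\langle(1+\epsilon_j)F_j\rangle.
\end{equation*}

\begin{lem}(The Kuznetsov formula)\label{lem:kuz}
There are linear maps $w\mapsto H_w^\pm$, defined on smooth functions supported in $[1/2,1]$, with the following properties. If $w^{(i)}\ll T^\epsilon$ for all $i$ and $1\leq m,n\leq T^4$, then up to a negligible error
\begin{multline*}
\sum_j\alpha_jw\Big(\frac{t_j}T\Big)\lambda_j(m)\lambda_j(\pm n)+\frac2\pi\int_0^\infty w\Big(\frac tT\Big)\frac{\tau_t(m)\tau_t(n)}{|\zeta(1+2it)|^2}\,dt\\
=\mathbf 1_{m=\pm n}\,\frac2{\pi^2}\int_0^\infty t\,w\Big(\frac tT\Big)dt+\sum_{c\geq1}\frac{S(m,\pm n;c)}{c}H_w^\pm\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{multline*}
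For any fixed $\epsilon'>0$, the terms with $\sqrt{mn}/c\leq T^{2-\epsilon'}$ (for the sign $+$) or $\sqrt{mn}/c\leq T^{1-\epsilon'}$ (for the sign $-$) have a negligible sum. Moreover,
\begin{equation}\label{eq:H}
H_w^+(x)=\sum_\pm e^{\pm ix}U_w^\pm(x),\quad (U_w^\pm)^{(i)}\ll T^{1-2i+\epsilon},\quad (H_w^-)^{(i)}\ll T^{1-i+\epsilon},
\end{equation}
with $U_w^\pm$ linear in $w$.
\end{lem}

\begin{proof}
Let $\kappa(v)=-\pi^{-2}\int s^{-1}w(s)\cos(2sv)\,ds$. This is a Schwartz function all of whose moments vanish. Fix an even smooth function $\vartheta$ supported in $[-1,1]$ and equal to $1$ near $0$. Define
\begin{equation*}
k(v)=\frac{d^2}{dv^2}\big(\kappa(Tv)\vartheta(v)\big),\qquad h(t)=\frac{\pi}{2t\tanh(\pi t)}\int k(v)\cos(2tv)\,dv.
\end{equation*}
Then $h$ is even, holomorphic in $|\Im t|<1$ and rapidly decreasing. By Fourier inversion, $h(t)-w(|t|/T)\ll(T+|t|)^{-l}$ for real $t$ and every $l$. We apply Kuznetsov's formulas \cite[Theorems 2.2 and 2.4]{Mot} to $h$. By the Mehler-Sonine integrals (cf.\ \cite[Sections 4 and 5]{Li}), the Bessel transforms are
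\begin{equation*}
H_w^+(x)=\int k(v)\cos(x\cosh v)\,dv,\qquad H_w^-(x)=\int k(v)\cos(x\sinh v)\,dv.
\end{equation*}
Since $\int|k(v)||v|^l\,dv\ll T^{1-l+\epsilon}$, we obtain \eqref{eq:H} with
\begin{equation*}
U_w^\pm(x)=\frac12\int k(v)e^{\pm ix(\cosh v-1)}\,dv.
\end{equation*}

We may restrict these integrals to $|v|\leq T^{-1+\epsilon'/4}$ at a negligible cost. In the stated ranges of $x$, the phases $x(\cosh v-1)$ and $x\sinh v$ are then $O(T^{-\epsilon'/2})$. Taylor expansion and the vanishing of the moments of $\kappa$ show that $H_w^\pm(x)$ is negligible. Also $\int k=0$, whence $H_w^\pm(x)\ll x^2T^2$. Together these give $H_w^\pm(x)\ll x^{3/2}T^{-l}$ for every $l$, which can be summed over $c$ trivially.
\end{proof}

Diagonal terms are best expressed through a random model. Let $X(p)$ be independent random variables with the Sato-Tate distribution on $[-2,2]$. Define $X(n)$ by the Hecke relations, so that $\E[X(m)X(n)]=\mathbf 1_{m=n}$. We write $\|\cdot\|_k$ for the $L^k$-norm in this model. For a polynomial $B$ in the $X(p)$, we let $B_j$ be its value at $X(p)=\lambda_j(p)$. Put
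\begin{equation*}
\bL_p(s,\rho)=\prod_{i\leq r}\Big(1-\frac{\beta_i(p)X(p)}{p^s}+\frac{\beta_i(p)^2}{p^{2s}}\Big)^{-1},\qquad \bL(s,\rho)=\prod_p\bL_p(s,\rho).
\end{equation*}

Fix an even smooth function $\phi\geq0$ supported in $[-1,1]$ with $\int\phi=1$, and let $\Phi(s)=\int\phi(v)e^{sv}dv$. With $Q(t)=q(t/2\pi)^r$ and $Z^{-5}\leq\xi\leq Z^5$, we define
\begin{equation}\label{eq:S}
\begin{split}
\bS_\rho(\xi,t)&=\frac1{2\pi i}\int_{(2)}\bL(1/2+u,\rho)\,(\xi Q(t))^u\,\Phi(u\log Z)\frac{du}u\\
&=\sum_n\frac{a(n)X(n)}{\sqrt n}W\Big(\frac n{\xi Q(t)}\Big),
\end{split}
\end{equation}
where
\begin{equation*}
W(y)=\frac1{2\pi i}\int_{(2)}L(1+2u,\omega)\,y^{-u}\,\Phi(u\log Z)\frac{du}u.
\end{equation*}
The function $W$ vanishes for $y>Z$, and $y^iW^{(i)}(y)\ll T^\epsilon$ for $y\geq T^{-10}$. Let $S_j(\xi)=S_{j,\rho}(\xi)$ be the value of \eqref{eq:S} at $X=\lambda_j$, $t=t_j$. Let $S^E_t(\xi)$ be its value at $X=\tau_t$.

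\begin{lem}(The approximate functional equation)\label{lem:afe}
For $T/2\leq t_j\leq T$, we have $S_j(\xi)\ll T^{r/2+\epsilon}$ and
\begin{equation}\label{eq:afe}
L_j(\rho)=S_j(\xi)+\epsilon_j^rS_j(1/\xi)+O(T^{r/2-2+\epsilon}).
\end{equation}
Furthermore,
\begin{equation}\label{eq:means}
\langle S_j(\xi)^2\rangle\ll Z^C,\qquad \int_{T/2}^T|S_t^E(\xi)|^{4/r}dt\ll T^{2-\delta}.
\end{equation}
\end{lem}

\begin{proof}
We move the contour in \eqref{eq:S} to $\Re u=1/\log T$. There $(\xi Q)^u\ll1$ and $\Phi(u\log Z)\ll(1+|u|\log T)^{-l}$ for every $l$. The convexity bound $L_j(1/2+u,\rho)\ll(T+|u|)^{r/2+\epsilon}$ gives the first claim. On the same line, Stirling's formula gives
\begin{equation*}
L_j(1/2-u,\rho)=\epsilon_j^r\,Q(t_j)^{2u}L_j(1/2+u,\rho)\Big(1+O\Big(\frac{(1+|u|)^C}{T^2}\Big)\Big),
\end{equation*}
because the terms of order $1/t_j$ from the factors with $it_j$ and $-it_j$ cancel. Moving to $\Re u=-1/\log T$ and replacing $u$ by $-u$ proves \eqref{eq:afe}.

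For the first bound in \eqref{eq:means}, restrict the sum to $n\leq\xi Q(T)Z$, separate $n$ from $t_j$ by the integral defining $W$, and apply the spectral large sieve \cite[Theorem 2]{DI}. For the second, note that $\bL(s,\rho)$ specializes to $L(s+it,\rho)L(s-it,\rho)$. Any poles at $u=1/2\pm it$ have negligible residues. By H\"older's inequality it suffices to show that
\begin{equation*}
\int_{-Y}^Y|L(\sigma+it,\rho)|^{8/r}dt\ll Y^{2-\delta}\qquad(1/2\leq\sigma\leq3/4,\ Y\geq1).
\end{equation*}
Replacing $\psi$ by $\psi\oplus\psi$, we may assume that $r=2$. The second moment is then $O(Y^{1+\epsilon})$, by the mean value theorem for Dirichlet polynomials. We combine this with the subconvexity bound $L(\sigma+it,\rho)\ll(1+|t|)^{1/2-\delta}$ (see \cite{MV2}).
\end{proof}

\section{The twisted first moment}

\begin{thm}\label{thm:first}
For any ring class character $\chi$ and any $\ell\leq Z$, we have
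\begin{equation*}
\langle L_j(\rho_\chi)\lambda_j(\ell)\rangle_+=2\nu_\chi L(1,\omega)\frac{a(\ell)}{\sqrt\ell}+O(T^{-\delta}Z^C).
\end{equation*}
\end{thm}

\begin{proof}
By \eqref{eq:afe}, we may replace $L_j(\rho_\chi)$ by $2S_j(1)$. We apply Lemma \ref{lem:kuz} with $w_n(s)=w_0(s)W(n/Q(sT))$. Only $n\ll T^2Z$ occur, so $\sqrt{n\ell}\ll TZ$. For both signs, the continuous spectrum is admissible by \eqref{eq:means} and the bound $\zeta(1+2it)^{-1}\ll\log T$.

For the sign $+$, the Kloosterman terms are negligible. Since $\omega$ is non-principal, a shift to $\Re u=-1/4$ gives $W(y)=L(1,\omega)+O((yZ)^{1/4})$. The term $n=\ell$ thus yields
\begin{equation*}
\langle L_j(\rho_\chi)\lambda_j(\ell)\rangle=2L(1,\omega)\frac{a(\ell)}{\sqrt\ell}+O(T^{-\delta}Z^C).
\end{equation*}
If $\chi^2=1$, then $L_j(\rho_\chi)=L_j(\psi_1)L_j(\psi_2)$ vanishes for odd $u_j$. Passing to $\langle\cdot\rangle_+$ doubles the result, as required.

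If $\chi^2\neq1$, we must show that the Kloosterman terms with the sign $-$ are small. We may assume that $c\leq Z^2$. By \eqref{eq:H}, the function $f(n)=n^{-1/2}H^-_{w_n}(4\pi\sqrt{n\ell}/c)$ satisfies $|f(n)|+|nf'(n)|\ll n^{-1/2}T^{1+\epsilon}Z$. We open the Kloosterman sum and use Wilton's bound $\sum_{n\leq N}a(n)e(nx)\ll N^{1/2+\epsilon}$, which is uniform in $x$. By partial summation, these terms contribute $O(N_T^{-1}T^{1+\epsilon}Z^3)$.
\end{proof}

\section{The twisted second and third moments}

For a cuspidal theta series we need the second moment. In the statement we suppress $\rho=\rho_\chi$ and $t$ from the notation \eqref{eq:S}.

\begin{thm}\label{thm:second}
Let $\chi^2\neq1$ and $\xi=Z^5$, and put
\begin{equation*}
\mathbf Y_t=4\bS(1)^2+4\bS(1/\xi)\big(2\bS(1)-\bS(\xi)-\bS(1/\xi)\big).
\end{equation*}
For $\ell\leq Z$, we have
\begin{equation*}
\langle L_j(\rho_\chi)^2\lambda_j(\ell)\rangle=\int\E[\mathbf Y_tX(\ell)]\,d\mu_T(t)+O(T^{-\delta}Z^C).
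\end{equation*}
\end{thm}

For $Z^{-5}\leq\xi_1,\xi_2\leq Z^5$, let
\begin{equation*}
\mathcal D(\xi_1,\xi_2)=\int\E[\bS(\xi_1)\bS(\xi_2)X(\ell)]\,d\mu_T(t).
\end{equation*}
The point of the next lemma is that the off-diagonal main term depends on $\xi_1$ and $\xi_2$ only through their product.

\begin{lem}\label{lem:off}
There is a function $\mathcal O$, depending on $\chi$, $\ell$ and $T$, which vanishes on $(0,Z^{-5}]$ and satisfies
\begin{equation*}
\langle S_j(\xi_1)S_j(\xi_2)\lambda_j(\ell)\rangle=\mathcal D(\xi_1,\xi_2)+\mathcal O(\xi_1\xi_2)+O(T^{-\delta}Z^C).
\end{equation*}
\end{lem}

\begin{proof}
By the Hecke relations,
\begin{equation*}
\lambda_j(\ell)S_j(\xi_1)=\sum_{dk=\ell}\sum_m\frac{a(dm)\lambda_j(km)}{\sqrt{dm}}W\Big(\frac{dm}{\xi_1Q(t_j)}\Big).
\end{equation*}
Let $w[x,y]$ denote the function $s\mapsto w_0(s)W(x/Q(sT))W(y/Q(sT))$. We apply Lemma \ref{lem:kuz} with the sign $+$ and the weight $w[dm/\xi_1,n/\xi_2]$. The diagonal gives $\mathcal D(\xi_1,\xi_2)$, and the continuous spectrum is admissible by \eqref{eq:means}.

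In the Kloosterman terms we have $m,n\ll T^2Z^6$. Those with $c>Z^7$ or $mn\leq2T^4Z^{-2}$ are negligible. Fix a smooth function $\Omega$ equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. It remains to evaluate
\begin{equation*}
\mathcal K=\frac1{N_T}\sum_{dk=\ell}\sum_{c\leq Z^7}\frac1c\sum_{m,n}a(dm)a(n)S(km,n;c)F(m,n),
\end{equation*}
where
\begin{equation}\label{eq:F}
F(x,y)=\frac{\Omega(xyZ^2/T^4)}{\sqrt{dxy}}\,H^+_{w[dx/\xi_1,\,y/\xi_2]}\Big(\frac{4\pi\sqrt{kxy}}c\Big).
\end{equation}
This function is supported in $T^2Z^{-8}\ll x,y\ll T^2Z^6$. By \eqref{eq:H} and linearity in $w$, it has the form
\begin{equation*}
F(x,y)=\sum_\pm e\Big(\pm\frac{2\sqrt{kxy}}c\Big)F^\pm(x,y),\qquad x^iy^l\partial_x^i\partial_y^lF^\pm\ll T^{-1}Z^{C(1+i+l)}.
\end{equation*}

We write $S(km,n;c)=\sum_ve((kmv+n\bar v)/c)$, where $1\leq v\leq c$ and $(v,c)=1$. For each pair $(c,v)$ we fix a matrix $\gamma$ as in Lemma \ref{lem:vor} and apply that lemma to the sum over $n$. Writing the dual variable as $km+h$, with $h\in q^{-1}\mathbb Z$, we obtain
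\begin{equation*}
\mathcal K=\frac1{N_T}\sum_{dk=\ell}\sum_{c\leq Z^7}\frac1{c^2}\sum_v\sum_he\Big(-\frac{hv}c\Big)\sum_ma(dm)a_\gamma(km+h)F_h(m),
\end{equation*}
where the terms with $km+h=0$ are omitted and
\begin{equation*}
F_h(x)=\int_0^\infty F(x,y)\,\mathcal J\Big(\frac{(kx+h)y}{c^2}\Big)dy.
\end{equation*}
The argument of $\mathcal J$ is $\gg T^2Z^{-C}$ in absolute value. Hence the terms with $km+h<0$ are negligible. For $z\geq1$ we have $\mathcal J(z)=z^{-1/4}\sum_\pm e(\pm2\sqrt z)\mathcal J_\pm(z)$ with $z^i\mathcal J_\pm^{(i)}(z)\ll1$. So $F_h(x)$ is a sum of four integrals with the phases
\begin{equation*}
\pm\frac{2\sqrt y}c\big(\sqrt{kx+h}\pm\sqrt{kx}\big).
\end{equation*}
Each integration by parts in $y$ gains a factor $Z^{-C}T|\sqrt{kx+h}\pm\sqrt{kx}|$. The integrals with the inner sign $+$ are therefore negligible. Since
\begin{equation*}
T\big|\sqrt{kx+h}-\sqrt{kx}\big|\gg\min\big(Z^{-4}|h|,\,T|h|^{1/2}\big),
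\end{equation*}
the total contribution of $|h|>Z^{C_1}$ is negligible as well, for a suitable absolute $C_1$.

Now let $|h|\leq Z^{C_1}$. The integrals with the inner sign $+$ are negligible together with all their derivatives in $x$. In the other two, the amplitude is $O(T^{-2}Z^C)$ and the phase is
\begin{equation*}
\pm\frac{2h\sqrt y}{c(\sqrt{kx+h}+\sqrt{kx})}\ll Z^C.
\end{equation*}
It follows that $x^iF_h^{(i)}(x)\ll Z^{C(i+1)}$. We apply Lemma \ref{lem:shift} after a smooth dyadic partition of unity, and find that
\begin{equation*}
\mathcal K=\frac1{N_T}\sum_{dk=\ell}\sum_{c\leq Z^7}\sum_v\frac{c_\gamma(d,k)}{c^2}\iint F(x,y)\mathcal J\Big(\frac{kxy}{c^2}\Big)dx\,dy+O(T^{-1/6}Z^C).
\end{equation*}

By \eqref{eq:F}, the integrand is a function of $xy$, $x/\xi_1$ and $y/\xi_2$. The substitution $(x,y)\mapsto(sx,y/s)$ shows that the main term depends only on $\xi_1\xi_2$. We call it $\mathcal O(\xi_1\xi_2)$. Finally, on the support of $F$ we have $T^4Z^{-2}\leq xy\ll\xi_1\xi_2T^4Z^2$. So for large $T$ the function $F$ vanishes when $\xi_1\xi_2\leq Z^{-5}$.
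\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
Using \eqref{eq:afe} with the parameters $1$ and $\xi$, we get
\begin{equation*}
2S_j(1)-S_j(\xi)-S_j(1/\xi)\ll T^{-1+\epsilon}.
\end{equation*}
We multiply by $S_j(1/\xi)\lambda_j(\ell)$ and average. By \eqref{eq:means}, the result is $O(T^{-\delta}Z^C)$. On the other hand, we can evaluate it by Lemma \ref{lem:off}. Since $\mathcal O(1/\xi)=\mathcal O(1/\xi^2)=0$, this gives
\begin{equation*}
\mathcal O(1)=2\mathcal D(1,1/\xi)-\mathcal D(\xi,1/\xi)-\mathcal D(1/\xi,1/\xi)+O(T^{-\delta}Z^C).
\end{equation*}
By \eqref{eq:afe}, \eqref{eq:means} and Lemma \ref{lem:off} again,
\begin{equation*}
\langle L_j(\rho_\chi)^2\lambda_j(\ell)\rangle=4\mathcal D(1,1)+4\mathcal O(1)+O(T^{-\delta}Z^C).
\end{equation*}
Substituting for $\mathcal O(1)$ proves the theorem.
\end{proof}

When $\chi^2=1$, the central value factors, and it will be enough to know the third moment of each factor. Here only the diagonal contributes.

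\begin{thm}\label{thm:third}
For a real primitive character $\psi$ and $\ell\leq Z$, we have
\begin{equation*}
\langle L_j(\psi)^3\lambda_j(\ell)\rangle=4\int\E[\bS_\psi(1,t)\bS_{\psi\oplus\psi}(1,t)X(\ell)]\,d\mu_T(t)+O(T^{-\delta}Z^C).
\end{equation*}
\end{thm}

\begin{proof}
For even $u_j$, Lemma \ref{lem:afe} gives
\begin{equation*}
L_j(\psi)^3=2S_{j,\psi}(1)L_j(\psi)^2+O(T^{-1/2+\epsilon}).
\end{equation*}
This also holds for odd $u_j$, as $L_j(\psi)=0$. Applying \eqref{eq:afe} to $\psi\oplus\psi$, we get for both parities
\begin{equation*}
L_j(\psi)^3=4S_{j,\psi}(1)S_{j,\psi\oplus\psi}(1)+O(T^{-1/2+\epsilon}).
\end{equation*}
Now $S_{j,\psi}(1)\lambda_j(\ell)$ involves only $\lambda_j(m)$ with $m\ll TZ^2$, and $S_{j,\psi\oplus\psi}(1)$ only $\lambda_j(n)$ with $n\ll T^2Z$. We apply Lemma \ref{lem:kuz} with the sign $+$. The Kloosterman terms are negligible, because $\sqrt{mn}\ll(TZ)^{3/2}$. The continuous spectrum is admissible by H\"older's inequality and \eqref{eq:means}. The diagonal is the stated main term.
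\end{proof}

\section{Removing the harmonic weight}

For a set $\mathcal A$ of indices, put $\PT(\mathcal A)=\langle\mathbf 1_{\mathcal A}\rangle_+$. This measure is supported on even forms with $T/2\leq t_j\leq T$. By Lemma \ref{lem:kuz},
\begin{equation}\label{eq:zero}
\langle\lambda_j(\ell)\rangle_+=\mathbf 1_{\ell=1}+O(T^{-1+\epsilon})\qquad(\ell\leq Z),
\end{equation}
so its total mass tends to $1$. We say that a property holds for \emph{almost all} $j$ if the $\PT$-measure of the exceptions tends to $0$. From now on, $V=\log\log T$.

\begin{lem}\label{lem:remove}
With an absolute implied constant, we have
\begin{equation*}
\#\{j\in\mathcal A:t_j\leq T,\ \epsilon_j=1\}\gg\PT(\mathcal A)^2\,T^2.
\end{equation*}
Moreover, $V^{-1}\leq\alpha_j\leq V$ for almost all $j$.
\end{lem}

\begin{proof}
We have $\sum_{T/2\leq t_j\leq T}\alpha_j^2\ll T^2$ by \cite[Lemma 5]{Luo} (see also \cite[Lemma 2]{Liu}). The first claim follows by the Cauchy-Schwarz inequality. The same bound gives $\PT(\alpha_j>V)\ll1/V$, and Weyl's law gives $\PT(\alpha_j<1/V)\ll1/V$.
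\end{proof}

\section{Mollification and non-vanishing}\label{sec:moll}

We now fix $\eta$ so small that the errors in Theorems \ref{thm:first}, \ref{thm:second} and \ref{thm:third} and in \eqref{eq:zero} are $O(Z^{-3})$. Call a polynomial $B=\sum_{\ell\leq Z}c_\ell X(\ell)$ \emph{short} if $\|B\|_2\leq Z$. Then $\sum|c_\ell|\leq Z^2$. By linearity, those four formulas hold with $B$ in place of $X(\ell)$ and with error $O(Z^{-1})$.

Let $A\geq1$ be an absolute constant to be chosen shortly, and put
\begin{equation*}
y_1=T^{1/V^3},\qquad y_2=Z^{1/(20A)},\qquad \mathcal E_\rho(u)=\prod_{p\leq y_2}\bL_p(1/2+u,\rho),\qquad \mathcal E_\rho=\mathcal E_\rho(0).
\end{equation*}
If $\ell$ has no prime factor larger than $y$, the coefficient of $X(\ell)$ in $\prod_{p\leq y}\bL_p(1/2,\rho_\chi)$ is $\ell^{-1/2}a(\ell)\prod_{p\leq y}(1-\omega(p)/p)^{-1}$. Hence, for $y\in\{y_1,y_2\}$ and a short $B$ involving only the primes $p\leq y$, Theorem \ref{thm:first} reads
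\begin{equation}\label{eq:first}
\langle L_j(\rho_\chi)B_j\rangle_+=(2\nu_\chi+o(1))\,\E\Big[B\prod_{p\leq y}\bL_p(1/2,\rho_\chi)\Big]+O(Z^{-1}).
\end{equation}

Powers of Euler factors are defined through the series
\begin{equation}\label{eq:log}
\log\bL_p(s,\rho)=\frac{a(p)X(p)}{p^s}+\frac{b(p)(X(p^2)-1)}{2p^{2s}}+\cdots,
\end{equation}
in which the coefficient of $p^{-ks}$ is at most $4/k$ in absolute value. We set
\begin{equation*}
N_\rho=\frac1{2\pi i}\int_{(2)}\mathcal E_\rho(u)^{-1/2}\,y_2^{Au}\,\Phi(u\log y_2)\frac{du}u.
\end{equation*}
The coefficient of $p^{-ks}$ in $\bL_p(s,\rho)^{-1/2}$ is a real polynomial of degree at most $k$ in $X(p)$. Thus $N_\rho$ is a real linear combination of the $X(\ell)$ with $\ell\leq y_2^{A+1}\leq Z^{1/10}$. Our mollifier is
\begin{equation*}
M_\chi=\begin{cases}N_{\rho_\chi}^2,&\chi^2\neq1,\\ N_{\psi_1}^2N_{\psi_2}^2,&\rho_\chi=\psi_1\oplus\psi_2.\end{cases}
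\end{equation*}

We will use the following elementary fact. Let $z_p$ be independent complex random variables with $|z_p|\leq C\delta_pp^{-1/2}$ and $|\E z_p|\leq C\delta_p/p$, where $0\leq\delta_p\leq1$. Put $\Delta=\sum_p\delta_p/p$. Expanding each exponential shows that, for fixed $k$,
\begin{equation}\label{eq:prod}
\Big\|\exp\sum_pz_p\Big\|_k\leq e^{C_k\Delta},\qquad \Big\|\exp\sum_pz_p-1\Big\|_k\to0\quad\text{as }\Delta\to0.
\end{equation}
In particular, $\|\mathcal E_\rho^{\pm1}\|_k\leq(\log T)^{C_k}$.

Call a random variable $Y$, depending on $T$, \emph{tame} if $Y=Y'+Y''$, where $Y'$ depends only on the $X(p)$ with $p>y_1$, and for every $k$
\begin{equation*}
\limsup_{T\to\infty}\|Y'\|_k\leq C(k,A),\qquad\lim_{T\to\infty}\|Y''\|_k=0.
\end{equation*}
The bound $C(k,A)$ must not depend on the characters. Sums and products of a bounded number of tame variables are tame.

\begin{lem}\label{lem:tame}
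The variables $\bS_\rho(\xi,t)/\mathcal E_\rho$ are tame, uniformly for $Z^{-5}\leq\xi\leq Z^5$ and $T/2\leq t\leq T$. The variable $N_\rho\mathcal E_\rho^{1/2}$ is tame, and for large $T$
\begin{equation*}
\|N_\rho\mathcal E_\rho^{1/2}-1\|_k\leq C_ke^{-A},
\end{equation*}
where $C_k$ depends only on $k$.
\end{lem}

\begin{proof}
By \eqref{eq:log} and \eqref{eq:prod}, the product $\bL(1/2+u,\rho)$ converges in every $L^k$, uniformly on each half-plane $\Re u\geq\sigma>0$. We may therefore move the contour in \eqref{eq:S} and put $u=s/\log T$ with $\Re s=1$. There $|(\xi Q(t))^u|\leq e^3$ for large $T$, and $\Phi(u\log Z)=\Phi(\eta s)$ decays rapidly. The quotient $\bL(1/2+u,\rho)/\mathcal E_\rho$ is of the form $\exp\sum z_p$, with
\begin{equation*}
\delta_p=\min(1,|u|\log p)\quad(p\leq y_2),\qquad\delta_p=p^{-1/\log T}\quad(p>y_2).
\end{equation*}
Here $\Delta\leq\log(2+|s|)+O_A(1)$, and the primes $p\leq y_1$ contribute $O(|s|V^{-3})$ to $\Delta$. Let $Y'$ be the integral with the factors for $p\leq y_1$ omitted. The first part of \eqref{eq:prod} bounds $\|Y'\|_k$. The second part and dominated convergence give $\|Y''\|_k\to0$.

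For $N_\rho$ we move the contour to $\Re u=-1/\log y_2$ and obtain
\begin{equation*}
N_\rho\mathcal E_\rho^{1/2}=1+\frac1{2\pi i}\int_{(-1)}\Big(\frac{\mathcal E_\rho}{\mathcal E_\rho(s/\log y_2)}\Big)^{1/2}e^{As}\,\Phi(s)\frac{ds}s.
\end{equation*}
On this line $|p^{-u}|\leq e$ for $p\leq y_2$. So \eqref{eq:prod} applies with $\delta_p=\min(1,|u|\log p)$ and $\Delta\leq\log(2+|s|)+C$. Since $|e^{As}|=e^{-A}$, the stated bound follows. Tameness follows as before.
\end{proof}

By Lemma \ref{lem:tame}, we can fix $A$, independently of $\chi$, so that for large $T$
\begin{equation}\label{eq:A}
\E[\mathcal E_{\rho_\chi}M_\chi]\geq3/4.
\end{equation}

Let $\Xi$ be a finite set of ring class characters of $K$, no two of which are inverse to each other. Put
\begin{equation*}
\mathcal P_\chi=\sum_{p\leq y_1}\frac{a_\chi(p)X(p)}{\sqrt p},\qquad G_\chi=\frac{\mathcal P_\chi}{\sqrt{\nu_\chi V}},\qquad G=(G_\chi)_{\chi\in\Xi}.
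\end{equation*}
The summands are independent, bounded and centered. By \eqref{eq:cheb}, the joint moments of $G$ therefore converge to those of the standard Gaussian measure $\mathcal N$ on $\mathbb R^\Xi$. Any fixed polynomial in $G$ has length $T^{o(1)}$ and is short. By \eqref{eq:zero}, the vector $G_j$ under $\PT$ also converges to $\mathcal N$, in moments and hence in distribution.

\begin{lem}\label{lem:lower}
There is an absolute constant $c_0>0$ such that, for $\chi\in\Xi$ and any open convex set $\mathcal U\subset\mathbb R^\Xi$,
\begin{equation*}
\liminf_{T\to\infty}\PT\big(G_j\in\mathcal U,\ L_j(\rho_\chi)M_{\chi,j}\geq1/2\big)\geq c_0\,\mathcal N(\mathcal U).
\end{equation*}
\end{lem}

\begin{proof}
Write $\Lambda_j=L_j(\rho_\chi)M_{\chi,j}\geq0$. Let $R\neq0$ be a fixed real polynomial on $\mathbb R^\Xi$, and put $m_R=\int R^2d\mathcal N$. If $Y$ is tame, then $Y'$ is independent of $G$, and so
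\begin{equation}\label{eq:indep}
\E[YR(G)^2]=\E[Y]\,m_R+o(1),\qquad|\E[Y]|\leq C+o(1).
\end{equation}
A product of $R(G)^2$ and at most six factors $N_\rho$ is short. By \eqref{eq:first}, \eqref{eq:A} and \eqref{eq:indep},
\begin{equation}\label{eq:m1}
\langle\Lambda_jR(G_j)^2\rangle_+\geq\tfrac32m_R+o(1).
\end{equation}

Next we claim that
\begin{equation}\label{eq:m32}
\langle\Lambda_j^{3/2}R(G_j)^2\rangle_+\leq Cm_R+o(1).
\end{equation}
Note that $\langle F_j\rangle_+\leq2\langle F_j\rangle$ when $F_j\geq0$. If $\chi^2\neq1$, we use $\Lambda_j^{3/2}\leq1+\Lambda_j^2$ and Theorem \ref{thm:second}. The variable
\begin{equation*}
\mathbf Y_tM_\chi^2=\big(\mathbf Y_t/\mathcal E_{\rho_\chi}^2\big)\big(\mathcal E_{\rho_\chi}M_\chi\big)^2
\end{equation*}
is tame by Lemma \ref{lem:tame}, so \eqref{eq:indep} gives \eqref{eq:m32}. If $\chi^2=1$, we use
\begin{equation*}
\Lambda_j^{3/2}\leq L_j(\psi_1)^3N_{\psi_1,j}^6+L_j(\psi_2)^3N_{\psi_2,j}^6
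\end{equation*}
and Theorem \ref{thm:third}. Since $\mathcal E_{\psi\oplus\psi}=\mathcal E_\psi^2$, the variable $\bS_\psi\bS_{\psi\oplus\psi}N_\psi^6$ is tame, and \eqref{eq:m32} follows in the same way.

The forms with $\Lambda_j<1/2$ contribute at most $m_R/2+o(1)$ to \eqref{eq:m1}. H\"older's inequality and \eqref{eq:m32} then give
\begin{equation*}
m_R+o(1)\leq\big\langle\mathbf 1_{\Lambda_j\geq1/2}R(G_j)^2\big\rangle_+^{1/3}\,(Cm_R+o(1))^{2/3}.
\end{equation*}
Thus $\langle\mathbf 1_{\Lambda_j\geq1/2}R(G_j)^2\rangle_+\geq c_0m_R+o(1)$ with $c_0=C^{-2}$. By the convergence of $G_j$ in moments and in distribution, the lower limit in the lemma is at least
\begin{equation*}
c_0m_R-\int|R^2-\mathbf 1_{\mathcal U}|\,d\mathcal N.
\end{equation*}
Polynomials are dense in $L^2(\mathcal N)$, so we may let $R\to\mathbf 1_{\mathcal U}$.
\end{proof}

The next lemma follows the method of \cite{RS1}.

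\begin{lem}\label{lem:upper}
For almost all $j$, we have
\begin{equation*}
L_j(\rho_\chi)\leq V^C\exp\Big(\mathcal P_{\chi,j}-\frac{\nu_\chi V}2\Big),\qquad M_{\chi,j}\leq V^C\exp\Big(-\mathcal P_{\chi,j}+\frac{\nu_\chi V}2\Big).
\end{equation*}
\end{lem}

\begin{proof}
We drop the subscript $\chi$. Let $n=2\lceil V^2\rceil$ and $E(z)=\sum_{k\leq n}z^k/k!$. Since $n$ is even, $E$ is positive on $\mathbb R$. Taylor's theorem gives
\begin{equation}\label{eq:exp}
|E(z)-e^z|\leq e^{|z|}\frac{|z|^{n+1}}{(n+1)!}\leq2^{-n}e^{3|z|}.
\end{equation}
By \eqref{eq:prod}, $\|e^{|\mathcal P|}\|_k\leq e^{C_kV}$. Hence $\|E(\pm\mathcal P)-e^{\pm\mathcal P}\|_4\ll e^{-V^2}$. As $y_1^n=T^{o(1)}$, the polynomials $E(-\mathcal P)$ and $ME(\mathcal P)$ are short.

Let $\mathcal E_1=\prod_{p\leq y_1}\bL_p(1/2,\rho)$. By \eqref{eq:log} and \eqref{eq:cheb}, for large $T$ we have
\begin{equation*}
\Big|\log\mathcal E_1-\mathcal P+\frac{\nu V}2-\sum_{p\leq y_1}\frac{b(p)X(p^2)}{2p}\Big|\leq C\log V.
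\end{equation*}
The last sum has independent centered terms of size $O(1/p)$, so its exponential moments are bounded. Also $\|\mathcal E_1/\mathcal E_\rho\|_k\ll V^{C_k}$ by \eqref{eq:prod}, because $\sum_{y_1<p\leq y_2}1/p\leq3\log V+C$. From \eqref{eq:first}, \eqref{eq:zero} and Lemma \ref{lem:tame} we now get
\begin{align*}
\langle L_j(\rho)E(-\mathcal P_j)\rangle_+&\ll\E[\mathcal E_1e^{-\mathcal P}]+e^{-V^2/2}\ll V^Ce^{-\nu V/2},\\
\langle M_jE(\mathcal P_j)\rangle_+&\ll\E\Big[M\mathcal E_\rho\cdot\frac{\mathcal E_1}{\mathcal E_\rho}\cdot\frac{e^{\mathcal P}}{\mathcal E_1}\Big]+1\ll V^Ce^{\nu V/2}.
\end{align*}
Both averaged quantities are non-negative. By Markov's inequality, for almost all $j$ they are at most $V$ times these bounds. Finally, almost all $j$ have $|\mathcal P_j|\leq V$, and then $E(\pm\mathcal P_j)\sim e^{\pm\mathcal P_j}$ by \eqref{eq:exp}.
\end{proof}

It follows that, outside a set of $\PT$-measure $o(1)$, every $\chi\in\Xi$ satisfies $|G_{\chi,j}|\leq V^{1/4}$ and
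\begin{equation}\label{eq:up}
\log L_j(\rho_\chi)\leq\sqrt{\nu_\chi V}\,G_{\chi,j}-\frac{\nu_\chi V}2+C\log V,
\end{equation}
and, provided that $L_j(\rho_\chi)M_{\chi,j}\geq1/2$, also
\begin{equation}\label{eq:down}
\log L_j(\rho_\chi)\geq\sqrt{\nu_\chi V}\,G_{\chi,j}-\frac{\nu_\chi V}2-C\log V.
\end{equation}
We can now prove the three theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Take $\Xi=\{\chi\}$, and let $\mathcal U$ be a non-empty open interval whose closure lies in $(a,b)$. The result follows from Lemma \ref{lem:lower}, the bounds \eqref{eq:up} and \eqref{eq:down}, and Lemma \ref{lem:remove}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Xi$ and $\Sigma$ be as in Lemma \ref{lem:wald}. Put $\nu=\min_{\chi\in\Xi}\nu_\chi$ and $\Xi_0=\{\chi\in\Xi:\nu_\chi=\nu\}$. For $\chi\in\Xi_0$ and $\theta>0$, let
\begin{equation*}
\mathcal U_\chi=\{v\in\mathbb R^\Xi:v_\chi>v_{\chi'}+\theta\text{ for all }\chi'\in\Xi_0\setminus\{\chi\}\}.
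\end{equation*}
These sets are open, convex and disjoint. We fix $\theta$ so small that $\sum_{\chi\in\Xi_0}\mathcal N(\mathcal U_\chi)\geq1/2$. Let $\mathcal A$ be the set of $j$ for which some $\chi\in\Xi_0$ satisfies
\begin{equation*}
G_j\in\mathcal U_\chi,\qquad L_j(\rho_\chi)M_{\chi,j}\geq1/2.
\end{equation*}
By Lemma \ref{lem:lower}, $\PT(\mathcal A)\geq c_0/2+o(1)$.

Take $j\in\mathcal A$ outside the exceptional set above, with its character $\chi$. We compare \eqref{eq:down} for $\chi$ with \eqref{eq:up} for $\chi'\neq\chi$. If $\chi'\in\Xi_0$, the difference is at least $\theta\sqrt V-C\log V$. If $\chi'\notin\Xi_0$, then $\nu_\chi=1$ and $\nu_{\chi'}=2$, and the difference is at least $V/2-CV^{3/4}$. So for large $T$
\begin{equation}\label{eq:dom}
L_j(\rho_\chi)=(\log T)^{-\nu/2+o(1)},\qquad L_j(\rho_{\chi'})\leq e^{-\theta\sqrt V/2}L_j(\rho_\chi)\quad(\chi'\neq\chi).
\end{equation}

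By \eqref{eq:zero}, the vector $(\lambda_j(p))_{p\in\Sigma}$ converges in distribution to a product of Sato-Tate measures. Each $I_{\chi,p}$ is continuous near $[-2,2]$ and has finitely many zeros there. Hence, for almost all $j$, all the products $\prod_{p\in\Sigma}|I_{\chi,p}(\lambda_j(p))|$ lie in $[V^{-1},V]$. Lemma \ref{lem:wald} and \eqref{eq:dom} then give
\begin{equation*}
P_\chi(j)\neq0,\qquad |P_{\chi'}(j)|\leq Ve^{-\theta\sqrt V/4}|P_\chi(j)|\quad(\chi'\neq\chi).
\end{equation*}
For large $T$ this forces $P_{\mathcal C}(u_j)\neq0$. Thus $\PT(P_{\mathcal C}(u_j)\neq0)\geq c_0/3$ for $T\geq T_0(\mathcal C)$. Lemma \ref{lem:remove} and Weyl's law complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\Xi$ be a set of representatives of the class group characters modulo inversion. Then $\min_{\chi\in\Xi}\nu_\chi$ is the number $\nu$ in the statement. Put $\Pi_\chi(j)=\sum_{\mathfrak a}\chi(\mathfrak a)u_j(z_{\mathfrak a})$. The point $z_{\mathfrak a^{-1}}$ is equivalent to $-\bar z_{\mathfrak a}$, so $\Pi_{\bar\chi}(j)=\Pi_\chi(j)$ for even $u_j$. With $h(D)$ the class number, Fourier inversion gives
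\begin{equation*}
h(D)\,u_j(z_{\mathfrak a})=\sum_{\chi\in\Xi}\frac{2\Re\chi(\mathfrak a)}{\nu_\chi}\,\Pi_\chi(j).
\end{equation*}
No coefficient vanishes, since $\chi(\mathfrak a)=\pm i$ would force the order of $\mathfrak a$ to be divisible by $4$.

The argument leading to \eqref{eq:dom} applies to this $\Xi$. Together with Lemma \ref{lem:remove}, it gives a set of $\PT$-measure at least $c_0/3$ on which \eqref{eq:dom} holds for some $\chi$ and $V^{-1}\leq\alpha_j\leq V$. On this set, \eqref{eq:zhang} shows that
\begin{equation*}
|u_j(z_{\mathfrak a})|^2\asymp_D\alpha_jL_j(\rho_\chi)=(\log T)^{-\nu/2+o(1)}
\end{equation*}
for every class $\mathfrak a$. By Lemma \ref{lem:remove}, the set contains at least $cT^2$ forms, with $c>0$ absolute.
\end{proof}

\end{document}
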